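# The large-dimension shift of the entanglement transition in random unitary circuits with measurements

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the rate at which the entanglement transition of a monitored Haar random circuit approaches bond percolation as the qudit dimension $q$ grows. There are universal constants $c,C>0$ such that the Born-averaged von Neumann entropy obeys an area law for measurement probabilities $p\ge 1/2-c/q$ and a volume law for $p\le 1/2-C/q$. The proof takes place at finite $q$ and uses no replica limit. It treats the circuit as a tensor network on near-critical percolation clusters, where each pivotal bond degrades entanglement by an amount of order $1/q$. The main technical step is a multiscale estimate of Born-averaged purities that loses only a constant factor over all scales.

## I. Introduction

Generic unitary gates entangle a many-body system, while local measurements disentangle it. In a qudit chain, this competition produces a transition from volume-law to area-law entanglement as the measurement probability $p$ increases [1,2]. Measurements also cut the bonds of the circuit, so an area law holds once $p$ exceeds the percolation threshold $1/2$ [1]. How much earlier does the entanglement disappear?

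Bao, Choi, and Altman [3] and Jian, You, Vasseur, and Ludwig [4] mapped the problem to replica spin models. At infinite qudit dimension $q$, analytic continuation in the replica number gives $p_c=1/2$. Reference [3] left the $1/q$ corrections open, and Ref. [4] identified them as a relevant perturbation of percolation. A shift of order $1/q$ was later argued for near a directed-percolation transition in a related circuit [5]. These arguments are not rigorous; see Ref. [6] for a recent review. A replica-free lower bound on entanglement was obtained by McGinley, Ho, and Malz [7] for shallow two-dimensional circuits.

In this paper, we prove that the shift is of order exactly $1/q$. We know of no earlier proof of this order.

## II. Overview

### A. Main result

We use the circuit of Ref. [3]. A ring of $N$ qudits starts in a product state and evolves under $T$ brickwork layers of independent Haar gates. After each layer, each qudit is measured with probability $p$. The weak measurements of Ref. [3] correspond to $p=\sin^2\alpha$.

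Let $\bar S_A$ be the von Neumann entropy of an interval $A$, averaged over gates, measurement locations, and Born-distributed outcomes. Let $L(p)$ be the characteristic length of square-lattice bond percolation.

**Theorem.** *There are universal constants $c,C>0$ such that the following holds for all $q\ge2$, $N$, $T$, and $A$.*

*(a) If $p\ge \frac12-\frac cq$, then $\bar S_A\le C\,L(\frac12+\frac cq)\log q$.*

*(b) If $p\le\frac12-\frac Cq$, then $\bar S_A\ge c\,m/L(p)-C$, where $m=\min(|A|,N-|A|,T)$.*

Thus any transition point between the two laws satisfies

$$\frac cq\le \frac12-p_c(q)\le\frac Cq .$$

### B. Origin of the scale $1/q$

Within one correlation length, a near-critical cluster has about $1/|p-1/2|$ pivotal bonds. Each is a bottleneck of dimension $q$, and a product of random $q\times q$ matrices purifies after about $q$ factors [8,9]. Equating these numbers gives the shift.

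The volume law is the harder direction. A contour bound of the type in Ref. [7] involves square roots of purities and assigns each bottleneck a weight $q^{-1/2}$. A second-moment calculation gives the correct weight $1/q$, but the Born normalization fluctuates throughout the network. We therefore renormalize the state on a sequence of scales up to $L(p)$, and use contours only beyond that length.

Section III sets up the tensor network. Sections IV and V prove parts (a) and (b), and Sec. VI discusses what remains open. The appendices contain two estimates.

## III. Mapping to random tensor networks

### A. Born-weighted networks

Gates and world-line segments form the vertices and edges of a square lattice. An edge is *closed* if it is measured and *open* otherwise. We call this configuration $\omega$. Distances use the maximum norm in space-time. Constants never depend on $q,p,N,T$.

A *network* is a finite graph whose unpaired half-edges are called *legs*. Each half-edge carries $\mathbb C^q$. The vertices carry independent random tensors of mean squared norm one, with laws invariant under a unitary on any half-edge.

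Contracting each edge with $q\langle\Phi|$, where $\Phi$ is a normalized Bell state, gives a vector $\Psi$ on the legs. Its weight $w=\|\Psi\|^2$ has mean one. The Born average is

$$\langle f\rangle=\mathbb E\,[\,w\,f(\Psi/\sqrt w)\,].$$

For a set $F$ of legs, let $G_F$ be the reduced operator of $|\Psi\rangle\langle\Psi|$ and $P(F)=\operatorname{Tr}G_F^2/w^2$ its purity. We call $F$ *nontrivial* if it contains some but not all legs.

We use three facts.

- **(N1)** Given $\omega$, the circuit is a network. A gate has tensor $U/q$, with closed and initial half-edges contracted with $\sqrt q\langle0|$. Indeed, invariance makes all outcome strings contribute equally.
- **(N2)** A subnetwork may be replaced by one vertex carrying a unit vector drawn from its Born law. This preserves the mean of every quantity homogeneous of degree two in its tensor, including all Born averages.
- **(N3)** A legless part attached by a single edge may be removed and that edge closed. By (N2), it only supplies a Haar random vector.

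### B. Second moments

Let $\mathbb S_a$ swap two copies of the half-edge $a$. Write the operator on an edge $aa'$ as $q^2|\Phi\rangle\langle\Phi|=1+\Delta$. Averaging over a Haar unitary on either half-edge gives

$$\mathbb E\Delta=0,\qquad \mathbb E\,\Delta\otimes\Delta=\mu\,(\mathbb S_a-\tfrac1q)(\mathbb S_{a'}-\tfrac1q),\qquad \mu=\frac{q^2}{q^2-1}.$$

For a Hermitian operator $X$ and disjoint sets of legs $A,F$, define

$$\beta_X(A,F)=\operatorname{Tr}\Big[X^{\otimes2}\,\mathbb S_A\prod_{a\in F}(\mathbb S_a-\tfrac1q)\Big].$$

This is the squared Hilbert–Schmidt norm of the part of $X_{A\cup F}$ that is traceless on each leg in $F$. Hence

$$0\le\beta_X(A,F)\le \operatorname{Tr}X_{A\cup F}^2\le\|X\|_1^2. \tag{1}$$

Joining tensors along an edge set $\mathcal E$ gives

$$\mathbb E\operatorname{Tr}G_A^2=\sum_{F\subset\mathcal E}\mu^{|F|}\prod_v\mathbb E\,\beta_v(A,F). \tag{2}$$

Here $F$ is identified with its half-edges, and $\beta_v$ involves only those at $v$. We call $v$ *split* if $A\cup F$ contains some but not all of its half-edges.

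Replacing an edge operator by $\Delta$ or by $1$ forces that edge into or out of $F$. Indicators of unitarily invariant events at individual vertices can be inserted on both sides.

For a gate tensor $\Theta=U/q$, with swaps $\mathbb S_o,\mathbb S_i$ on its outputs and inputs, the Weingarten formula [10] reads

$$\mathbb E(|\Theta\rangle\langle\Theta|)^{\otimes2}=\frac{1+\mathbb S_o\mathbb S_i-q^{-2}(\mathbb S_o+\mathbb S_i)}{q^4(q^4-1)}. \tag{3}$$

A gate with $d\ge2$ open half-edges therefore has

$$\mathbb E\operatorname{Tr}G_F^2\le(1-q^{-4})^{-1}(q^{-|F|}+q^{-(d-|F|)}).$$

Taking $F=\emptyset$ gives $\operatorname{Var}w\le2q^{-2}$. Separating the event $w<1/2$, we obtain

$$\langle P(F)\rangle\le2\,\mathbb E\operatorname{Tr}G_F^2+4\operatorname{Var}w\le Cq^{-\min(|F|,d-|F|)}. \tag{4}$$

### C. Near-critical percolation

Let $\Lambda_r(x)$ be the square of radius $r$ about $x$. We say that $x$ has *four arms from $s$ to $r$* if two open paths cross $\Lambda_r(x)\setminus\Lambda_s(x)$ and are not connected within it. Let $\pi(s,r)$ be the probability of this event at $p=1/2$, with $\pi=1$ for $r\le s$. Put $\pi(r)=\pi(10,r)$ and $n(r)=r^2\pi(r)$.

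We use the following standard results [11–13], where $\asymp$ means equality up to constant factors.

- **(P1)** For $s\le r\le r'$, we have $\pi(s,r)\pi(r,r')\asymp\pi(s,r')$ and $\pi(r,2r)\ge c$. Also $n(s)\le C(s/r)^\eta n(r)$ for some $\eta\in(0,1)$.
- **(P2)** Kesten's relation holds: $|p-\frac12|\,n(L(p))\asymp1$.
- **(P3)** At scales up to $RL(p)$, four-arm probabilities are at most $C_R\pi$. For $p\ge1/4$, annuli of fixed shape at these scales contain a dual circuit with probability at least $c_R$. For $p<1/4$, $L(p)$ is bounded.
- **(P4)** Rectangles of fixed shape and size $RL(p)$ are crossed with probability tending to one as $R\to\infty$, uniformly in $p$. The crossing is open for $p<1/2$ and dual for $p>1/2$.

Appendix A derives two consequences. Related estimates appear in Refs. [14,15].

**Lemma 1.** *Let $r\le RL(p)$.*

*(i) For $10\le s\le r$, let $Y$ count the points of $s\mathbb Z^2$ in a square of side $r$ that have four arms from $s$ to $r$. Then $\mathbb E\exp[\lambda Yn(s)/n(r)]\le C_{\lambda,R}$ for every $\lambda>0$.*

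*(ii) The minimum number of open edges separating $\Lambda_r$ from the exterior of $\Lambda_{2r}$ exceeds $k$ with probability at most $C_Re^{-c_Rk^2}$.*

## IV. Area-law phase

### A. Purification along a chain

A *chain of length $M$* consists of disjoint nonempty sets of gates $V_1,\dots,V_M$ without legs, and open edges $e_0,\dots,e_M$. The open edges leaving $V_i$ are required to be exactly $e_{i-1}$ and $e_i$.

For a set $E$ of legs, define

$$\mathcal C=\big\langle\sqrt{1-P(E)}\big\rangle=2^{-1/2}\,\mathbb E\|(1-\mathbb S_E)\Psi^{\otimes2}\|.$$

**Lemma 2.** *If a network contains a chain of length $M$, then*

$$\mathcal C\le\mathcal C(\text{chain deleted})+3e^{-3M/(16q)}\sup_\chi\mathcal C(\text{chain replaced by }\chi).$$

*Here $\chi$ is a two-leg unit vector with independent Haar rotations on its legs.*

*Proof.* For a two-leg network, let $h=\mathbb E(w^2-\operatorname{Tr}G^2)$, where $G$ is the reduced operator on one leg.

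Consider one set $V_i$, with legs $a,b$. Label the half-edges of the gate carrying $a$ as $(a,1)$ on one side and $(2,3)$ on the other. By (N2), replace the rest of $V_i$ by a unit vector on $1,2,3,b$. This vector includes $|0\rangle$ for closed half-edges, and a Bell pair if $b$ belongs to the same gate.

In terms of the purities of this vector, Eq. (3) gives

$$\frac h{1-1/q}=\mathbb E\,\frac{1-P(b)+q^{-2}[P(1)-P(23)]}{1-q^{-4}}\le\frac{1-q^{-1}+q^{-2}}{1-q^{-4}}\le1-\frac3{8q}.$$

By Eq. (2), joining two such networks in series gives $h=h_1h_2/(1-1/q)$. Cauchy–Schwarz now shows that the whole chain satisfies $\langle\sqrt{1-P}\rangle\le e^{-3M/(16q)}$.

Write its normalized state as $\psi=x\psi_0+y\psi_1$, where $\psi_0$ is the leading Schmidt product and $\psi_1\perp\psi_0$. Then $y^2\le1-P$. As a symmetric matrix, $\psi^{\otimes2}-x^2\psi_0^{\otimes2}$ has trace norm at most $3y$. Its Takagi decomposition therefore gives

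$$\psi^{\otimes2}=x^2\psi_0^{\otimes2}+\sum_jc_j\chi_j^{\otimes2},\qquad \sum_j|c_j|\le3y,$$

with unit vectors $\chi_j$. Conditional on the Schmidt coefficients, the two leg bases are Haar random. Thus $\psi_0$ is equivalent to closing the two end edges. Since $\Psi^{\otimes2}$ is linear in $\psi^{\otimes2}$, the triangle inequality finishes the proof. ∎

### B. Long chains in near-critical clusters

Call $z$ *blocked* if the annulus $\Lambda_{4\ell}(z)\setminus\Lambda_\ell(z)$ contains at most $k$ chains, each of length at least $M$, such that every open crossing runs through one of them.

**Lemma 3.** *For each $\delta>0$, there are $R,k,c_1$ with the following property. If $0<y\le c_1/M$, $\ell=RL(\frac12+y)$, and $p\ge\frac12-y$, then $z$ is blocked with probability at least $1-\delta$.*

*Proof.* We use sprinkling on pivotal edges, in the spirit of Ref. [16]. Take $c_1\le1/10$. Choose $R$ so that, at $p=\frac12+y$, the middle annulus $\Lambda_{3\ell}\setminus\Lambda_{2\ell}$ has a dual circuit with probability at least $1-\delta/3$. This also handles all larger $p$.

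For $|p-\frac12|\le y$, (P1) and (P2) give $\ell\le CL(p)$ and $yn(\ell)\le C$. A *cut* is an inclusion-minimal set of open edges in the middle annulus that meets every open crossing. Mark edges independently with probability $5y$. Closing the marked edges raises $p$ to at least $\frac12+y$. Hence a fully marked cut, possibly empty, exists with probability at least $1-\delta/3$.

*Marked cuts are well separated.* Closing a cut $\Gamma$ changes the probability of a configuration by a factor at least $(2/3)^{|\Gamma|}$. Afterwards, each of its edges has four arms to distance $\ell/2$.

Let $Y$ count the edges of the middle annulus with such arms, and let $X\le Y^2$ count pairs of them within distance $\epsilon\ell$. Summing over dyadic separations $d$ gives

$$\mathbb EX\le C\ell^2\sum_{d\le\epsilon\ell}d^2\pi(d)^2\pi(d,\ell)\le C\epsilon^\eta n(\ell)^2.$$

The expected number of marked cuts containing a close pair is at most

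$$\mathbb E[(8y)^2X(1+8y)^Y]\le C\epsilon^{\eta/2},$$

by Cauchy–Schwarz and Lemma 1(i). Fix $\epsilon$ so that this is below $\delta/3$. Every remaining cut has at most $k=C\epsilon^{-2}$ edges. Each of these has four arms to distance $\epsilon\ell/2$ in $\omega$ itself. Let $Y'$ count the edges with that property.

*Their edges have many substitutes.* For $e\in\Gamma$, consider all $e'$ such that $\Gamma-e+e'$ is a cut. Sum first over $\Gamma-e$. The expected number of separated marked cuts in which some edge has at most $M$ substitutes is then at most

$$5yM\,\mathbb E(1+5y)^{Y'}\le C_\epsilon\, yM.$$

This is below $\delta/3$ for small $c_1$.

*The substitutes form a chain.* Contract the inner and outer boundaries to two vertices, and close $\Gamma-e$. The substitutes are then bridges between these vertices. They have a linear order $e_0,\dots,e_{M'}$, with $M'\ge M$, and divide the cluster into pieces $V_0,\dots,V_{M'+1}$.

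Minimality of $\Gamma-e+e_0$ and $\Gamma-e+e_{M'}$ forces every edge of $\Gamma-e$ to join $V_0$ to $V_{M'+1}$. The intermediate pieces therefore form a chain in $\omega$. Any crossing that uses $e$ traverses this whole chain. ∎

### C. Decay of entanglement

Fix a small $\delta$, take $M=\lceil\lambda q\rceil$ with $3ke^{-3\lambda/16}\le\delta$, and choose $y=c/q\le c_1/M$. We may assume $N\ge100\ell$, since otherwise part (a) is immediate.

Close any deterministic set of edges. Then detach an open edge $e$ at depth $d$ below the final time, making its halves two new legs $E$. We claim that

$$\mathbb E_\omega\,\mathcal C\le Ce^{-d/(12\ell)}. \tag{5}$$

Use a grid of mesh between $\ell/2$ and $\ell$. Extend $\omega$ below the initial time, treating the missing gates as deleted. Initially, let $\mathcal U$ contain only the grid point nearest $e$. Repeatedly test the first untested grid point whose distance from $\mathcal U$ lies in $[10\ell,12\ell]$.

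If the point is not blocked in $\omega$, it *fails*. Otherwise, apply Lemma 2 to its chains in turn. A chain that has already lost an edge $e_i$ needs no action, while the surviving gates of any other chain still form a chain. The point fails on the first branch that inserts a vector $\chi$. It *passes* on the branch that deletes all chains.

Add each failed point to $\mathcal U$. Its box $\Lambda_{4\ell}$ is then disjoint from the boxes of all later tests. A pass has weight at most one. A failure has total weight at most $\mathbf 1_{\text{not blocked}}+\delta$.

Stop when $\mathcal U$ comes within $20\ell$ of the final time, or when no test remains. In the latter case, $\mathcal C=0$. Indeed, a path from $e$ to the output would reach distance $11\ell$ from $\mathcal U$ and then cross the annulus of a passed point. In the former case, use $\mathcal C\le1$.

A history with $f$ failures has at most $C(f+1)$ tests, so there are at most $2^{C(f+1)}$ such histories. Its failed annuli are disjoint, so its mean weight is at most $(2\delta)^f$. Reaching the final time requires $f\ge d/(12\ell)-2$. Summing proves Eq. (5) when $\delta$ is a sufficiently small universal constant.

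We now turn to the entropy. Keeping $e$ open amounts to a Bell measurement of $E$, and closing it amounts to a product-basis measurement. Either measurement lowers the average entropy of $A$ by an amount between $0$ and $S_E$. The upper bound follows from monotonicity of the Holevo quantity, since the remaining state is pure after the measurement.

The largest eigenvalue on $E$ is at least $P(E)$, and $\dim E=q^2$. Hence $\langle S_E\rangle\le(2+2\log q)\mathcal C$. This bounds the change in entropy caused by closing $e$.

Close, one edge at a time, the world lines of the two end qudits of $A$. The final network has no entanglement across the boundary of $A$. The two output legs cost at most $2\log q$, and Eq. (5) controls the other edges. Thus

$$\bar S_A\le C\log q\sum_{d\ge0}e^{-d/(12\ell)}\le C\ell\log q,$$

which proves part (a).

## V. Volume-law phase

### A. Purity of a near-critical block

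A *block* is a connected open subgraph, with all other open half-edges at its vertices regarded as legs. The central estimate, proved in Appendix B, is the following.

**Proposition 4.** *For all $R,k,\delta,\kappa>0$, there is $\theta>0$ with the following property. Suppose $\ell\le RL(p)$ and $n(\ell)\le\theta q$. On an event of probability at least $1-\delta$, determined by $\omega$ in $\Lambda_{10\ell}$, every block $K\subset\Lambda_\ell$ with at most $k$ legs satisfies*

$$\sum_{F\ \mathrm{nontrivial}}\langle P_K(F)\rangle\le\kappa .$$

By (P2), the hypothesis holds at any fixed multiple of $L(p)$ once $\frac12-p\ge C/q$ with $C$ large enough.

### B. Domain-wall expansion

We adapt the contour expansion of Ref. [7] to these blocks. Let $B$ be the complement of $A$. Tile space-time with square cells of side $\ell=RL(p)$, with a cell corner at an endpoint of $A$ at time $T$. We may assume $m\ge C\ell$.

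To keep the percolation estimates away from the final boundary, let $A$ and $B$ each continue the monitored circuit for time $50\ell$. They omit gates joining the two parties and measure the adjacent wires.

If a cell $z$ contains an open circuit surrounding its central half-size square, choose one such circuit and an edge $e_z$ on it, by a fixed local rule. In the first row of cells above time $T$, each party detaches its edges $e_z$ and keeps both halves. Physically, it stores the outgoing qudit and feeds in half of a local Bell pair. All remaining outputs are measured.

Call the retained legs $A'$ and $B'$. Local operations cannot increase average entanglement. Using $S\ge-\log P$ and Jensen's inequality, we find

$$\bar S_A\ge-2\log\mathbb E_\omega\mathbb E\,\|G_{A'}\|_2. \tag{6}$$

**Good pairs.** Two adjacent cells $z,z'$ form a *good pair* if the following hold, with boxes centered on the pair.

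1. Both circuits exist and are joined by an open path within $z\cup z'$.
2. At most $k/4$ open edges separate $\Lambda_{2\ell}$ from the exterior of $\Lambda_{4\ell}$.
3. The event of Proposition 4 holds at scale $4\ell$, with $\kappa=(3/4)^k\delta^2$.

Choose $R$, then $k\ge400$, and then the constant in $\frac12-p\ge C/q$. By (P4), Lemma 1(ii), and Proposition 4, a pair away from the omitted gates is good with probability at least $1-3\delta$.

For a good pair, remove the separating edges and all chosen edges. The remaining component $K$ containing the two circuits is a block with at most $k$ legs. Both halves of $e_z$ and of $e_{z'}$ are among them.

**The expansion.** Label the first row above time $T$ by $-$ on the side of $A$ and $+$ on the side of $B$. For a cell below this row, write the operator on $e_z$ as $\Delta+1$, and label the two terms $-$ and $+$. A cell without $e_z$ has only the $+$ term.

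Trace the interface between $-$ and $+$ downward from the endpoint of $A$, using a fixed turning rule. Expand an edge only when its cell is queried. Stop on leaving the square of radius $m/2$ about that endpoint. This decision tree gives an exact decomposition

$$G_{A'}=\sum_\gamma G_\gamma.$$

The interface repeats no step and cannot leave through the labeled row. Its length $j$ is therefore at least $m/(2\ell)-C$. Each step queries at most two cells, so there are at most $4^j$ terms of length $j$. Each contains at most $2j$ factors of $\Delta$.

Every step passes between a $-$ cell and a $+$ cell. Choose at least $j/C_0-C_0$ of these pairs, mutually at distance at least $100\ell$ and away from the omitted gates. Here $C_0$ is universal, and the choice depends only on $\gamma$.

Suppose $g$ of the chosen pairs are good. Replace their blocks by Born-distributed unit vectors. Contract everything else into a Hermitian operator $X$, leaving the edges incident to these blocks uncontracted. Expanding each $\Delta$ as a difference of two positive operators shows that $\mathbb E\|X\|_1\le2^{2j}$.

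Condition on $X$ and apply Eqs. (1) and (2) to the remaining edges. Each selected block is split, because $A'\cup F$ contains the edge in its $-$ cell and excludes the edge in its $+$ cell. Consequently,

$$\mathbb E\big[\|G_\gamma\|_2^2\,\big|\,X\big]\le\|X\|_1^2(\mu^k\kappa)^g\le\|X\|_1^2\,\delta^{2g}.$$

Goodness is independent for the chosen pairs. Hence

$$\mathbb E_\omega\mathbb E\|G_{A'}\|_2\le\sum_{j\ge m/(2\ell)-C}16^j(4\delta)^{j/C_0-C_0}\le Ce^{-m/(2\ell)}$$

for a sufficiently small universal $\delta$. Equation (6) proves part (b).

## VI. Discussion and outlook

The theorem establishes the large-$q$ limit predicted in Refs. [3,4] and fixes the order of its leading correction. It also shows that the limit is singular. At $p=1/2$, the von Neumann entropy is bounded for every finite $q$.

No numerical value of a percolation exponent enters the proof. With the expected exponent $\nu=4/3$, the decay length in Eq. (5) is of order $q^{4/3}$. This agrees with the crossover generated by the dimension-$5/4$ perturbation identified in Ref. [4].

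We have not proved that the transition point is unique. The theorem confines every possible transition to the stated window. The constants are not optimized, and part (b) is empty for small $q$. Whether $q(\frac12-p_c)$ converges remains open, as does the universality class at finite $q$.

## Appendix A: Proof of Lemma 1

**Part (i).** By covering with a bounded number of squares, it suffices to consider $r/s$ a power of two. Put

$$\nu(r)=n(r)/n(s)\asymp(r/s)^2\pi(s,r),\qquad Z(r,y)=\sup\mathbb E(1+y)^Y-1,$$

where the supremum is over positions of the square. We prove by induction on $r$ that, for suitable constants $B,\lambda_0$,

$$Z(r,y)\le By\nu(r)\quad\text{whenever } y\nu(r)\le\lambda_0. \tag{A1}$$

By (P1), fix a large power of two $g$ such that $100\nu(d/g)\le\nu(d')$ whenever $gs\le d\le d'$. Expand $(1+y)^Y-1$ over nonempty sets of counted points. Sets of diameter at most $gs$ contribute at most $C_1y\nu(r)$ when $\lambda_0$ is small. Set $B=2C_1$.

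A set of diameter in $(d,2d]$, with $d\ge gs$ dyadic, lies in one of $C(r/d)^2$ squares of side $4d$. The annulus from $4d$ to $r/2$ around this square has four arms, which costs $C\pi(d,r)$.

Divide the square into $16g^2$ subsquares of side $d/g$. Let $Y_i$ count the points in subsquare $i$ with arms to distance $d/g$, and put $v_i=(1+y)^{Y_i}-1$. These variables are independent of the outer annulus.

The set meets two subsquares, say $1$ and $2$, that are far enough apart for $v_1,v_2$ to be independent. With $W=\prod_i(1+v_i)$, Hölder's inequality gives

$$\mathbb E[v_1v_2W]\le(\mathbb Ev_1^{3/2}\,\mathbb Ev_2^{3/2})^{2/3}(\mathbb EW^3)^{1/3}.$$

Since $v^{3/2}\le(1+v)^2-1$, the induction hypothesis gives $\mathbb Ev_i^{3/2}\le Z(d/g,3y)\le By\nu(d)$. The subsquares form 16 families of independent variables. A second application of Hölder's inequality yields

$$\mathbb EW^3\le[1+Z(d/g,100y)]^{g^2}\le2$$

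for small $\lambda_0$. All these sets therefore contribute at most

$$C_g\sum_d\frac{\nu(r)}{\nu(d)}[By\nu(d)]^{4/3}\le C_g'B^{4/3}\lambda_0^{1/3}\,y\nu(r).$$

Reducing $\lambda_0$ proves Eq. (A1).

For arbitrary $\lambda$, divide the square into squares of side $\epsilon r$, where $\nu(\epsilon r)/\nu(r)$ is small compared with $\lambda_0/\lambda$. Apply Eq. (A1) and the same 16-family argument. If $r/s$ is too small for this subdivision, then $Y$ is bounded in terms of $\lambda$.

**Part (ii).** We may assume $p\ge1/4$ and $k\le Cr$, since the other cases are immediate. By Menger's theorem, the event requires $k$ edge-disjoint crossings.

Divide the annulus into $j=\lfloor\epsilon k\rfloor$ concentric rings. Every crossing of a ring crosses one of $Cj$ small annuli. By (P3), each small annulus is crossed with probability at most $1-c$. The van den Berg–Kesten inequality bounds the probability of $k$ disjoint crossings of one ring by

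$$\binom{k+Cj}{k}(1-c)^k\le e^{-c'k}$$

for small $\epsilon$. The rings are independent, which gives the claim. ∎

## Appendix B: Proof of Proposition 4

### 1. Choice of scales

Choose $L_*$ with $n(L_*)\asymp q$, and set

$$b=\eta/100,\qquad u_j=L_*^{(1+b)^{-j}},\qquad \ell_j=L_*/u_j,\qquad t_j=n(\ell_j)/q.$$

Thus $\ell_0=1$ and $\ell_j/\ell_{j-1}=u_j^b$. Let $J\ge1$ be the first index with $\ell_J\ge\ell$. As $\theta\to0$, both $q$ and $u_J$ tend to infinity. Below, $o(1)$ refers to this limit and is uniform in $j,q,p$. By (P1),

$$c/q\le t_j\le Cu_j^{-\eta},\qquad t_{j-1}\le Cu_j^{-b\eta}t_j. \tag{B1}$$

For $1\le j<J$ and $z\in\ell_j\mathbb Z^2\cap\Lambda_{2\ell}$, choose a minimum set of open edges separating $\Lambda_{\ell_j}(z)$ from the exterior of $\Lambda_{2\ell_j}(z)$. Call it a level-$j$ *separator*. We require two conditions.

1. Each level-$j$ separator has at most $(\log u_j)^{3/4}$ edges.
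2. For $1\le j\le J$, $s\in\{10,10\ell_{j-1}\}$, and dyadic $r\in[s,4\min(\ell_j,\ell)]$, each grid square of side $r$ meeting $\Lambda_{2\ell}$ contains at most $[n(r)/n(s)]\log^2(L_*/r)$ points of $s\mathbb Z^2$ with four arms from $s$ to $r$.

At most two values of $s$ occur for each $r$. By Lemma 1, the probability that either condition fails is at most

$$C\sum_ju_j^2e^{-c(\log u_j)^{3/2}}+C\sum_{r\le4\ell}(L_*/r)^2e^{-\log^2(L_*/r)}=o(1).$$

Fix a configuration satisfying both conditions.

### 2. A hierarchy of blocks

We may assume the given block has at least two legs. Using (N3), remove all legless parts attached by a single edge.

The resulting block has level $J$. For $1\le j<J$, its level-$j$ blocks are the components left after removing separators of levels $j$ and higher. Level-zero blocks are single gates. Every block in this hierarchy has at least two legs and no legless part attached by one edge.

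A level-$j$ block has diameter at most $4\ell_j$. For $j\ge1$, a square of radius $20\ell_j$ contains at most

$$k+C\sum_{i\ge j}(\log u_i)^{3/4}\le C(\log u_j)^{3/4}$$

legs of level-$j$ blocks. In particular, each such block has $u_j^{o(1)}$ subsets of legs. It consists of at most $u_j^{2b+o(1)}$ level-$(j-1)$ blocks, its *children*, joined by at most $u_j^{2b+o(1)}$ edges.

Call a child *separating* if it carries a leg of its parent $K$, or if its removal disconnects two legs of $K$. Call a half-edge an *$F$-bridge* if detaching it from its vertex divides $K$ into two sides, one having exactly the legs $F$. A leg itself counts as such a half-edge. Write $\mathrm{br}_K(F)$ for the number of $F$-bridges.

For a level-$j$ block with $j\ge1$, we claim that

$$\#\{\text{separating children}\}\le u_j^{o(1)}\frac{t_j}{t_{j-1}},\qquad \sum_{F\ \mathrm{nontrivial}}\frac{\mathrm{br}_K(F)}q\le u_j^{o(1)}t_j. \tag{B2}$$

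Assign each child to a nearest point $x\in s\mathbb Z^2$, with $s=10\ell_{j-1}$. Each point receives at most $u_j^{o(1)}$ children.

Suppose a child is separating and the distance from $x$ to the nearest leg lies in $[2r,4r)$, where $r\ge s$. Two components of the remaining block cross the annulus from $s$ to $r$ around $x$. They cannot be connected within this annulus. Such a connection would have to use a leg, or pass through a pruned part that is attached by only one edge. Thus $x$ has four arms.

For each leg and each $r$, these points occupy a bounded number of $r$-squares. Sum condition 2 over legs and dyadic $r$, using

$$\sum_{r\le4\ell_j}n(r)\log^2(L_*/r)\le Cn(\ell_j)\log^2u_j.$$

Points within distance $Cs$ of a leg contribute $u_j^{o(1)}$ more. This proves the first bound. The same argument with $s=10$ counts bridges and proves the second.

### 3. Induction over scales

Construct the Born law of each block by joining the Born-distributed unit vectors of its children. Let $w$ be the weight of this joining step, and put $\epsilon_j=u_j^{-b}$.

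Single gates are *good*. A level-$j$ block is *bad* in any of the following cases, and good otherwise:

- at least two children are bad;
- a separating child is bad;
- no child is bad, but $w<1-\epsilon_j$.

These labels are invariant under unitaries on the legs. The conditional mean of $w$ given the children's labels is therefore one. In particular, those labels remain independent under Born weighting.

We prove, for every nontrivial $F$, that

$$\Pr(K\text{ bad})\le t_j^{3/2},\qquad \langle P_K(F);\text{good}\rangle\le a_j\frac{\mathrm{br}_K(F)}q+t_j^{7/4}. \tag{B3}$$

Here $a_0$ is universal and $a_j=a_{j-1}(1+\epsilon_j)/(1-\epsilon_j)$. The constants $a_j$ are uniformly bounded, since $\sum_j\epsilon_j=o(1)$. Equation (4) proves the case $j=0$.

For the induction step, write $u=u_j$, $\epsilon=\epsilon_j$, $t=t_j$, and $t'=t_{j-1}$. Equations (B2) and (B3) give

$$D:=\sum_{\text{children }K'}\ \sum_{F\ \mathrm{nontrivial}}\langle P_{K'}(F);\text{good}\rangle\le u^{2b+o(1)}t'=o(1).$$

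By Eq. (B1), every factor $\mu^{|F|}$ in Eq. (2) is at most $1+\epsilon$.

**Second moment with no bad child.** Since $K$ is connected, the patterns on its split children determine the whole set $F$. By Eq. (1), terms with at least two split children contribute at most $(1+\epsilon)D^2$.

In a term with exactly one split child, insert the two parts of Eq. (B3). A bridge of that child contributes only if it is an $A$-bridge of $K$, and it then contributes exactly once. For nontrivial $A$, the split child must also be separating. Hence

$$\mathbb E[\operatorname{Tr}G_A^2;\text{no bad child}]\le(1+\epsilon)\Big[a_{j-1}\frac{\mathrm{br}_K(A)}q+u^{o(1)}\frac t{t'}t'^{7/4}+D^2\Big]. \tag{B4}$$

For $A=\emptyset$, every nonempty $F$ splits a child. No bridge contributes, because $K$ has at least two legs and no legless part attached by one edge. Removing the term $F=\emptyset$ gives

$$\mathbb E[(w-1)^2;\text{no bad child}]\le u^{2b+o(1)}t'^{7/4}+2D^2. \tag{B5}$$

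**Probability of a bad block.** Use union bounds for the first two cases and Chebyshev's inequality with Eq. (B5) for the third. On the third event, the Born weight is less than one. We obtain

$$\Pr(K\text{ bad})\le u^{4b+o(1)}t'^3+u^{o(1)}t\,t'^{1/2}+u^{6b+o(1)}t'^{7/4}.$$

By Eq. (B1) and $b=\eta/100$, this is at most $t^{3/2}$ for small $\theta$.

**Purity of a good block.** If no child is bad, then $w\ge1-\epsilon$. This event contributes at most $(1-\epsilon)^{-1}$ times Eq. (B4).

Otherwise, exactly one child is bad, and it is not separating. Condition on that child being bad, and bound all its purities by one. The legs of $K$ remain connected without it, so every term in Eq. (2) splits another child. The conditional second moment, restricted to the other children being good, is at most $u^{o(1)}D$.

Now use $wP(A)\le\|G_A\|_2$ and Cauchy–Schwarz. Summing over the bad child, this case contributes at most

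$$u^{2b+o(1)}t'^{3/2}D^{1/2}\le u^{3b+o(1)}t'^2.$$

Combining the two cases gives

$$\langle P_K(A);\text{good}\rangle\le a_j\frac{\mathrm{br}_K(A)}q+u^{o(1)}t\,t'^{3/4}+u^{4b+o(1)}t'^2.$$

By Eq. (B1), the last two terms sum to at most $t^{7/4}$. This completes the induction.

At level $J$, bound the purity by one on the bad event. Equations (B1)–(B3) yield

$$\sum_{F\ \mathrm{nontrivial}}\langle P_K(F)\rangle\le u_J^{o(1)}t_J\le u_J^{-\eta+o(1)},$$

which is below $\kappa$ for sufficiently small $\theta$. ∎
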